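\documentclass[11pt,leqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{property}{Property}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert#1\rvert\!\rvert\!\rvert}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\et}{e^{\tau\varphi}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Real}{Re}

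\title{Carleman estimates and uniform controllability for finite element
approximations of the heat equation on unstructured meshes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Carleman estimate for conforming finite elements of any degree $p$ on arbitrary shape-regular meshes of a Lipschitz polytope. The discrete estimates available so far require Cartesian grids that are uniform or vary smoothly. Ours holds for values of the large parameter up to a multiple of $h^{-\gamma}$, where $h$ is the mesh size and $\gamma=4p/(4p+1)$, and we show that this range cannot be enlarged for any degree or dimension. It implies the Lebeau--Robbiano inequality for discrete eigenvalues up to a multiple of $h^{-2\gamma}$. As a result, controls of uniformly bounded cost, supported in an arbitrary open set, drive the semidiscrete heat equation in time $T$ to a state of size $\exp(-cTh^{-2\gamma})$. The analysis rests on an approximation of finite element functions by regular functions that intertwines the discrete and continuous Laplacians, to optimal order and in exponentially weighted norms.
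\end{abstract}

\section{Introduction}\label{sec:intro}
The heat equation can be driven to rest, in any positive time, by a source acting in an arbitrary open set $\omega$ \cite{FI,LR}. One proof goes through the Lebeau--Robbiano inequality \cite{JL,LZ}: every combination $v$ of Dirichlet eigenfunctions with eigenvalues at most $\lambda$ satisfies
\begin{equation}\label{eq:LR}
\norm{v}_{L^2(\Om)}\le C e^{C\sqrt\lambda}\norm{v}_{L^2(\omega)}.
\end{equation}
This inequality follows from a Carleman estimate, and it remains true on polytopes \cite{AEWZ}. These properties need not survive discretization. An example of Kavian, described in \cite{Zuazua}, shows that the five-point scheme on a square has an eigenfunction supported on the diagonal, which no control away from the diagonal can influence. One therefore asks for controls whose cost is bounded independently of $h$, and which leave a final state that tends to zero with $h$ as fast as possible. The aim of this paper is to obtain such a result, with an exponentially small final state, for the standard finite element method on unstructured meshes.

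For finite differences on Cartesian grids, the question was answered by Boyer, Hubert and Le~Rousseau \cite{BHL1,BHL2}. On grids that are uniform or are smooth images of uniform grids, they proved a discrete Carleman estimate for values of the large parameter up to a multiple of $h^{-1}$. They deduced \eqref{eq:LR} for $\lambda\le ch^{-2}$, and hence a final state of size $\exp(-ch^{-2})$. Parabolic estimates on such grids are given in \cite{BLR}, and three-ball inequalities on lattices in \cite{FRRS}. All of these proofs use a discrete calculus that depends on the structure of the grid. Nonuniform grids in one dimension can also be treated by the method of moments \cite{ABM}.

Much less is known on general meshes. Labb\'e and Tr\'elat \cite{LT} transfer the controllability of the continuous equation to a broad class of discretizations, but their final state is only as small as a power of $h$. Resolvent methods give the observability of low frequencies on general meshes for conservative equations \cite{Ervedoza,Miller12}, under a geometric condition on $\omega$. We refer to \cite{Boyer,Zuazua} for surveys. To our knowledge, a Carleman estimate for finite elements on unstructured meshes has remained open, as has an exponentially small final state for arbitrary $\omega$, even for piecewise linear elements in the plane.

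Our approach comes from the analysis of domain decomposition preconditioners by Smears \cite{Smears}. There, a discontinuous piecewise polynomial is approximated by an $H^2$-regular function, which is obtained by solving a Poisson problem with a discrete Laplacian as datum. Duality shows that the error has optimal order, and results for regular functions can then be brought back to the discrete space. A related construction is the elliptic reconstruction of \cite{MN}. We use this idea to avoid discrete calculus altogether: the Carleman estimate is applied only to the regular approximant. Three changes are needed. The inverse Laplacian is not uniformly bounded in exponentially weighted norms, so we replace it by a resolvent. A Carleman estimate loses half a power of the large parameter, so we iterate the construction until its defect has order $2p$. Finally, corners and edges destroy this order near the boundary, and we compensate with a Hardy term in the continuous estimate.

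\subsection{Main results}
Let $\Om\subset\R^d$ be a Lipschitz polytope, not necessarily convex. Let $\Delta_h$ be the Galerkin Laplacian for Lagrange elements of degree $p$ on a shape-regular mesh, which need not be quasi-uniform. Throughout,
\[
\gamma\coloneqq\frac{4p}{4p+1}.
\]
Theorem~\ref{thm:carleman} in section~\ref{sec:carleman} states that, on the cylinder $Q=\Om\times(0,3)$ and for suitable weights $\varphi$,
\begin{equation}\label{eq:intro_carleman}
\tau^{3/2}\norm{\et u_h}_{L^2(Q)}\lesssim\norm{\et(\p_y^2+\Delta_h)u_h}_{L^2(Q)}+\tau^{1/2}\norm{\et\p_yu_h}_{L^2(\omega\times\{0\})}
\end{equation}
whenever $\tau_0\le\tau\le ch^{-\gamma}$. It follows that \eqref{eq:LR} holds for the eigenfunctions of $-\Delta_h$ when $\lambda\le ch^{-2\gamma}$. By the reduction in section~\ref{sec:heat}, there are then controls of cost $e^{C/T}$ that leave a final state of relative size $\exp(C/T-cTh^{-2\gamma})$. For linear elements, $2\gamma=8/5$, and $2\gamma$ tends to the Cartesian value $2$ as $p$ grows.

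The main tool is Theorem~\ref{thm:approx} in section~\ref{sec:approx}. For each frequency $\sigma\le h^{-1}$, it provides a linear map $J$ from the finite element space into the domain of the Laplacian such that
\[
\norm{v_h-Jv_h}\lesssim\sigma^{-1}\norm{\nabla v_h},\qquad
\norm{\Delta Jv_h-J\Delta_hv_h}\lesssim\sigma^2(\sigma h)^{2p}\norm{v_h},
\]
apart from a term concentrated in a boundary layer of width $\sigma^{-1}$. These bounds hold in all weighted $L^2$-norms whose weights vary slowly at the scale $\sigma^{-1}$. In section~\ref{sec:proof} we take $\sigma$ proportional to $\tau$. The defect can then be absorbed if $\tau^2(\tau h)^{2p}$ is small compared with $\tau^{3/2}$, which explains the exponent $\gamma$.

Section~\ref{sec:sharp} shows that this exponent is sharp for every $p$ and $d$. The estimate \eqref{eq:intro_carleman} fails at $\tau=Kh^{-\gamma}$, for large $K$, on a Cartesian mesh whose step is halved across one hyperplane. The range $\tau\le ch^{-1}$ of smooth grids therefore does not extend to general meshes. This counterexample concerns the Carleman estimate only: we do not decide whether \eqref{eq:LR} itself can fail for $h^{-2\gamma}\ll\lambda\ll h^{-2}$.

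\section{Definitions}\label{sec:definitions}
Let $\Om\subset\R^d$, $d\ge1$, be a bounded connected open polytope whose boundary is locally the graph of a Lipschitz function. Let $\omega\subset\Om$ be open and nonempty, and set $\rho(x)\coloneqq\dist(x,\p\Om)$. The inner product and norm of $L^2(\Om)$ are $(\cdot,\cdot)$ and $\norm{\cdot}$, and a subscript indicates any other domain of integration. The notation $a\lesssim b$ means that $a\le Cb$, where $C$ may depend on $\Om$, $\omega$, $p$, the shape-regularity of the mesh and the function $\varphi$ of section~\ref{sec:carleman}. It does not depend otherwise on the mesh, nor on the parameters $\sigma$, $\tau$ and $\Lambda$.

\paragraph{Function spaces}
Let $\calD\coloneqq\{v\in H^1_0(\Om)\colon\Delta v\in L^2(\Om)\}$. On Lipschitz domains, the inverse of the Dirichlet Laplacian is bounded from $H^{s-1}(\Om)$ to $H^{s+1}(\Om)$ for $0\le s<1/2$ \cite{JK,Savare}. Taking $s=1/4$ and interpolating between $H^{-1}(\Om)$ and $L^2(\Om)$, we obtain
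\begin{equation}\label{eq:regularity}
\norm{v}_{H^{5/4}(\Om)}\lesssim\norm{\nabla v}^{3/4}\norm{\Delta v}^{1/4}\qquad\forall\,v\in\calD.
\end{equation}

\paragraph{Mesh conditions}
Let $\calT_h$ be a matching shape-regular mesh of $\Om$, made either of simplices or of parallelepipeds. The diameter of $K\in\calT_h$ is $h_K$, and $h\coloneqq\max_Kh_K$. For a fixed $p\ge1$, let $V_h\subset H^1_0(\Om)$ be the Lagrange space of total degree $p$ on simplices, or of partial degree $p$ on parallelepipeds. The operator $\Delta_h\colon V_h\to V_h$ is defined by
\[
(\Delta_hv_h,z_h)=-(\nabla v_h,\nabla z_h)\qquad\forall\,z_h\in V_h.
\]

\paragraph{Approximation}
Let $\widetilde K$ be the union of the elements that touch $K$. There is a linear operator $I_h\colon H^1_0(\Om)\to V_h$, with $I_hv|_K$ depending only on $v|_{\widetilde K}$, such that
\begin{equation}\label{eq:interp}
h_K^{-1}\norm{v-I_hv}_K+\norm{\nabla(v-I_hv)}_K\lesssim h_K^{t-1}\abs{v}_{H^t(\widetilde K)},\qquad t\in\{\tfrac54,2,3,\dots,p+1\},
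\end{equation}
whenever the right-hand side is finite \cite{EG,SZ}.

\paragraph{Weights}
We write $w\in\calW(\Lambda)$ if $w$ is positive and $\log w$ is Lipschitz with constant at most $\Lambda$. This class is closed under sums and reciprocals, and the constants add under products. Let $w\in\calW(\Lambda)$ with $\Lambda h\le1$. For $z\in V_h$, let $M_wz\in V_h$ be the nodal interpolant of $w^2z$. On an element $K$, the difference $M_wz-w^2z$ is unchanged if we subtract from $w^2$ its value at a point of $K$. The equivalence of norms on polynomials and the inverse inequality thus give
\[
\norm{w^{-1}(M_wz-w^2z)}_K+h_K\norm{w^{-1}\nabla(M_wz-w^2z)}_K\lesssim\Lambda h_K\norm{wz}_K,
\]
which is a form of the superapproximation property of \cite{NS}. Hence, for all square-integrable functions $f$ and vector fields $F$,
\begin{subequations}\label{eq:super}
\begin{align}
\abs{(f,M_wz)-(wf,wz)}&\lesssim\Lambda h\,\norm{wf}\,\norm{wz},\label{eq:super_a}\\
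\abs{(F,\nabla M_wz)-(wF,w\nabla z)}&\lesssim\Lambda\,\norm{wF}\,\norm{wz}.\label{eq:super_b}
\end{align}
\end{subequations}
The same bounds hold for $z\in H^1_0(\Om)$ with $w^2z$ in place of $M_wz$.

\section{Semidiscrete heat equations}\label{sec:heat}
Given $z_h(0)\in V_h$ and a control $g\in L^2(\omega\times(0,T))$, let $z_h\colon[0,T]\to V_h$ solve
\begin{equation}\label{eq:heat}
(\p_tz_h,v_h)+(\nabla z_h,\nabla v_h)=(g,v_h)_\omega\qquad\forall\,v_h\in V_h.
\end{equation}
Let $E_\lambda$ be the span of the eigenfunctions of $-\Delta_h$ with eigenvalues at most $\lambda$, and let $\Pi_\lambda$ be the $L^2$-orthogonal projection onto $E_\lambda$. The control of \eqref{eq:heat} reduces to the following property.

\begin{property}\label{prop:spectral}
There are $C_1\ge1$ and $\lambda_h>0$ such that
\[
\norm{v_h}\le C_1e^{C_1\sqrt\lambda}\norm{v_h}_\omega\qquad\forall\,v_h\in E_\lambda,\quad0<\lambda\le\lambda_h.
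\]
\end{property}

The reduction is known \cite{BHL1,LR}. We recall it in the form due to Miller \cite{Miller10}, in order to keep track of the constants.

\begin{lemma}\label{lem:control}
Assume Property~\ref{prop:spectral}. For every $T\in(0,1]$ and $z_h(0)\in V_h$, there is a control $g$ such that $\Pi_{\lambda_h}z_h(T)=0$ and
\[
\norm{g}_{\omega\times(0,T)}\le e^{C/T}\norm{z_h(0)},\qquad\norm{z_h(T)}\le e^{C/T-T\lambda_h/2}\norm{z_h(0)},
\]
where $C$ depends only on $C_1$.
\end{lemma}
\begin{proof}
Let $q(t)\coloneqq e^{t\Delta_h}q_0$ with $q_0\in E_{\lambda_h}$. Property~\ref{prop:spectral} applies to $\Pi_\lambda q(s)$ for every $\lambda>0$. If $t/2<s<t\le1$, then $\norm{q(s)-\Pi_\lambda q(s)}\le e^{-\lambda t/2}\norm{q_0}$, and therefore
\[
\norm{q(t)}\le\norm{q(s)}\le2C_1e^{C_1\sqrt\lambda}\bigl(\norm{q(s)}_\omega+e^{-\lambda t/2}\norm{q_0}\bigr).
\]
We square, average over $s$, and take $\sqrt\lambda=B/t$. If $B\ge6C_1$ is large enough and $D\coloneqq3C_1B$, this gives
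\[
e^{-D/t}\norm{q(t)}^2\le\int_0^t\norm{q(s)}_\omega^2\dd s+e^{-2D/t}\norm{q_0}^2.
\]
Apply this inequality on the intervals $(2^{-n-1}T,2^{-n}T)$, $n\ge1$. The sum telescopes to
\[
e^{-4D/T}\norm{q(T/2)}^2\le\int_0^{T/2}\norm{q(s)}_\omega^2\dd s.
\]
By the Riesz theorem, there is a $g$ on $\omega\times(0,T/2)$, of norm at most $e^{2D/T}\norm{z_h(0)}$, such that
\[
(z_h(0),q(T/2))+\int_0^{T/2}(g(t),q(T/2-t))_\omega\dd t=0\qquad\forall\,q_0\in E_{\lambda_h}.
\]
The left-hand side equals $(z_h(T/2),q_0)$, so $\Pi_{\lambda_h}z_h(T/2)=0$. Moreover, $\norm{z_h(T/2)}\le\norm{z_h(0)}+\norm{g}_{\omega\times(0,T/2)}$. Taking $g=0$ after time $T/2$ completes the proof.
\end{proof}

\section{Carleman estimates}\label{sec:carleman}
Let $Q\coloneqq\Om\times(0,3)$, with points $(x,y)$. The symbols $\nabla$ and $\Delta$ refer to $x$ only, while $\nabla_Q$ and $\Delta_Q=\p_y^2+\Delta$ involve all the variables. For $V=\calD$ or $V=V_h$, let $\calX(V)$ be the space of functions in $C^\infty([0,3];V)$ that vanish at $y=0$ and in a neighbourhood of $y=3$.

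\subsection{Weight functions}
Fix a triangulation of $\p\Om$, independently of $\calT_h$. We call its closed $(d-1)$-dimensional simplices \emph{facets}, and we denote the outward unit normal of a facet $F$ by $n_F$. Near any $x^*\in\p\Om$ we have $\Om=\{r>0\}$, where $r$ is the height above a Lipschitz graph. The function $r$ is piecewise affine and comparable to $\rho$ in $\Om$. On each piece, $\nabla r$ is a positive multiple of $-n_F$ for some facet $F\ni x^*$.

A function $\Psi\in C^\infty(\overline Q)$ is called \emph{admissible} if
\begin{enumerate}
\item[(i)] $\nabla_Q\Psi\ne0$ on $\overline Q$;
\item[(ii)] $\nabla\Psi\cdot n_F<0$ on $F\times[0,3]$ for every facet $F$;
\item[(iii)] $\p_y\Psi(\cdot,0)\ge0$ outside some compact set $\omega_0\subset\omega$.
\end{enumerate}

\begin{lemma}\label{lem:weight}
There is an admissible $\Psi$ such that $\Psi\ge-2$ for $y\le1$ and $\Psi\le-3$ for $y\ge2$.
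\end{lemma}
\begin{proof}
We first construct a smooth function $\psi$ such that $\nabla\psi(x)\cdot n_F<0$ whenever $x\in F$. Suppose that this condition holds at all points of the $(j-1)$-skeleton of $\p\Om$, which is empty for $j=0$. Let $\Sigma$ be an open $j$-simplex and let $x_\Sigma\in\Sigma$. The points of $\Sigma$ where the condition fails form a compact subset of $\Sigma$. The graph property at $x_\Sigma$ gives a vector $m$ with $m\cdot n_F<0$ for all facets $F\supset\Sigma$. These normals are orthogonal to $\Sigma$, so we may take $m$ orthogonal to $\Sigma$. Choose a smooth $\eta\ge0$ that equals one where the condition fails on $\Sigma$, and whose support meets the $j$-skeleton only in $\Sigma$. Adding $N\eta(x)\,m\cdot(x-x_\Sigma)$ to $\psi$ changes $\nabla\psi$ by $N\eta m$ on $\Sigma$, and does not change it on the rest of the $j$-skeleton. For large $N$, the condition then holds on $\Sigma$. Induction on $j$ yields $\psi$.

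Next, as in \cite[Lemma~1.1]{FI}, we perturb $\psi$ to a Morse function, and we move its finitely many critical points into $\omega$ by a diffeomorphism that is the identity near $\p\Om$. If $\Om$ is convex, and in particular if $d=1$, we simply take $\psi=-\abs{x-x_0}^2$ with $x_0\in\omega$. After an increasing affine change of its values, $0\le\psi\le1$. Let $\chi\in C_c^\infty(\omega)$ satisfy $0\le\chi\le1$ and be positive at the critical points of $\psi$. Set
\begin{equation}\label{eq:Psi}
\Psi(x,y)\coloneqq\psi(x)-y^2-y\chi(x).
\end{equation}
The derivative $\p_y\Psi$ vanishes only where $y=0$ and $\chi=0$, and there $\nabla\Psi=\nabla\psi\neq0$. The other assertions are immediate.
\end{proof}

\subsection{The continuous estimate}
The next lemma is the classical estimate of \cite{FI,Hormander} with an added Hardy term. We prove it because this term is essential below, and because functions in $\calD$ need not belong to $H^2(\Om)$. The boundary is handled by inner variations, as in \cite{Savare}.

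\begin{lemma}\label{lem:continuous}
Let $\Psi$ be admissible and let $\varphi\coloneqq e^{\alpha\Psi}$, with $\alpha$ fixed and sufficiently large. Then, for all sufficiently large $\tau$ and all $u\in\calX(\calD)$,
\begin{equation}\label{eq:continuous}
\tau^{3/2}\norm{\et u}_Q+\tau\norm{\rho^{-1}\et u}_Q\lesssim\norm{\et\Delta_Qu}_Q+\tau^{1/2}\norm{\et\p_yu}_{\omega_0\times\{0\}}.
\end{equation}
\end{lemma}
\begin{proof}
By (ii), each boundary point has a neighbourhood in which
\begin{equation}\label{eq:transversal}
\nabla\varphi\cdot\nabla r\ge c>0\quad\text{on every affine piece of }r,\text{ for all }y\in[0,3].
\end{equation}
Fix $y$, and let $\Phi_t$ be the flow of a smooth compactly supported extension of $X\coloneqq\nabla\varphi(\cdot,y)$. By \eqref{eq:transversal}, $\Phi_t(\Om)\subset\Om$ for $t\ge0$. If $v\in\calD$ is extended by zero, it follows that $v\circ\Phi_t^{-1}\in H^1_0(\Om)$. Now $v$ minimizes $z\mapsto\frac12\norm{\nabla z}^2+(\Delta v,z)$ over $H^1_0(\Om)$. The right derivative at $t=0$ of this functional along $v\circ\Phi_t^{-1}$ is therefore nonnegative, which means that
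\[
2(\Delta v,X\cdot\nabla v)\le\int_\Om\Div X\,\abs{\nabla v}^2-2DX(\nabla v,\nabla v)\dd x.
\]
Let $z\coloneqq\et u\in\calX(\calD)$. We apply the last inequality to $z(\cdot,y)$ for each $y$. The remaining terms of $(\Delta_Qz,\nabla_Q\varphi\cdot\nabla_Qz)_Q$ contain a $y$-derivative, and they can be integrated by parts because $\p_yz(\cdot,y)\in H^1_0(\Om)$. Writing $H$ for the Hessian of $\varphi$ in $(x,y)$, we find that
\begin{equation}\label{eq:rellich}
-2(\Delta_Qz,\nabla_Q\varphi\cdot\nabla_Qz)_Q\ge\int_Q\bigl[2H(\nabla_Qz,\nabla_Qz)-\Delta_Q\varphi\,\abs{\nabla_Qz}^2\bigr]+\int_{\Om\times\{0\}}\p_y\varphi\,\abs{\p_yz}^2.
\end{equation}
We have $\et\Delta_Qu=P_1z+P_2z+\tau(\Delta_Q\varphi)z$, where
\[
P_1z\coloneqq\Delta_Qz+\tau^2\abs{\nabla_Q\varphi}^2z,\qquad P_2z\coloneqq-2\tau\nabla_Q\varphi\cdot\nabla_Qz-2\tau(\Delta_Q\varphi)z.
\]
Integration by parts, \eqref{eq:rellich} and (iii) give
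\begin{multline*}
(P_1z,P_2z)_Q\ge\tau\int_Q\bigl[2H(\nabla_Qz,\nabla_Qz)+\Delta_Q\varphi\,\abs{\nabla_Qz}^2\bigr]\\
+\tau^3\int_Q\bigl[2H(\nabla_Q\varphi,\nabla_Q\varphi)-\Delta_Q\varphi\,\abs{\nabla_Q\varphi}^2\bigr]z^2-C\tau\norm{z}_Q^2-C\tau\norm{\p_yz}_{\omega_0\times\{0\}}^2.
\end{multline*}
Since $H=\varphi\,(\alpha^2\nabla_Q\Psi\otimes\nabla_Q\Psi+O(\alpha))$, condition (i) shows that, for large $\alpha$, the first bracket is nonnegative and the second is bounded below by a positive constant. We use $\norm{P_1z+P_2z}_Q^2\ge\norm{P_2z}_Q^2+2(P_1z,P_2z)_Q$ and absorb the terms of order $\tau^2\norm{z}_Q^2$. This bounds
\[
\tau^{3/2}\norm{z}_Q+\tau\norm{\nabla_Q\varphi\cdot\nabla_Qz}_Q
\]
by the right-hand side of \eqref{eq:continuous}.

Finally, let $\zeta\in C_c^\infty(Q)$ be supported in one of the neighbourhoods of \eqref{eq:transversal}. Then
\[
c\int_Q\frac{\zeta^2}{r^2}\le-\int_Q\zeta^2\,\nabla_Q\varphi\cdot\nabla_Q\frac1r=\int_Q\frac{\Div(\zeta^2\nabla_Q\varphi)}{r}\lesssim\norm{\zeta/r}_Q\bigl(\norm{\nabla_Q\varphi\cdot\nabla_Q\zeta}_Q+\norm{\zeta}_Q\bigr).
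\]
By density and a partition of unity, $\norm{z/\rho}_Q\lesssim\norm{\nabla_Q\varphi\cdot\nabla_Qz}_Q+\norm{z}_Q$, and \eqref{eq:continuous} follows.
\end{proof}

\subsection{The discrete estimate}
We can now state the main theorem. Sections~\ref{sec:approx} and~\ref{sec:proof} are devoted to its proof.

\begin{theorem}\label{thm:carleman}
Let $\Om$, $\omega$ and $V_h$ be as in section~\ref{sec:definitions}, and let $\varphi$ be as in Lemma~\ref{lem:continuous}. There are positive constants $\tau_0$ and $c$, which depend on the mesh only through its shape-regularity, such that
\begin{equation}\label{eq:carleman}
\tau^{3/2}\norm{\et u_h}_Q+\tau^{1/2}\norm{\et\nabla_Qu_h}_Q\lesssim\norm{\et(\p_y^2+\Delta_h)u_h}_Q+\tau^{1/2}\norm{\et\p_yu_h}_{\omega\times\{0\}}
\end{equation}
for all $u_h\in\calX(V_h)$ and all $\tau$ with $\tau_0\le\tau\le c\,h^{-\gamma}$.
\end{theorem}

\begin{corollary}\label{cor:control}
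Property~\ref{prop:spectral} holds with $\lambda_h=c_1h^{-2\gamma}$, where $c_1>0$ and $C_1$ depend only on $\Om$, $\omega$, $p$ and the shape-regularity of $\calT_h$. Consequently, for every $T\in(0,1]$ and $z_h(0)\in V_h$, there is a control for \eqref{eq:heat} such that $\Pi_{\lambda_h}z_h(T)=0$ and
\[
\norm{g}_{\omega\times(0,T)}\le e^{C/T}\norm{z_h(0)},\qquad\norm{z_h(T)}\le\exp\Bigl(\frac CT-\frac{c_1T}{2}\,h^{-8p/(4p+1)}\Bigr)\norm{z_h(0)}.
\]
\end{corollary}
\begin{proof}
We may assume that $\lambda$ is at least the first Dirichlet eigenvalue of $-\Delta$, since $E_\lambda=\{0\}$ otherwise. For $v_h\in E_\lambda$, let $A\coloneqq(-\Delta_h)^{1/2}$ and $U(y)\coloneqq A^{-1}\sinh(yA)v_h$. Then $(\p_y^2+\Delta_h)U=0$, $U(0)=0$ and $\p_yU(0)=v_h$. Moreover,
\[
y\norm{v_h}\le\norm{U(y)},\qquad\norm{U(y)}+\norm{\p_yU(y)}\le4e^{3\sqrt\lambda}\norm{v_h},\qquad0\le y\le3.
\]
Take $\Psi$ from Lemma~\ref{lem:weight}, so that $\varphi\ge\varphi_1\coloneqq e^{-2\alpha}$ for $y\le1$ and $\varphi\le\varphi_2\coloneqq e^{-3\alpha}$ for $y\ge2$. Let $\eta(y)$ be a smooth function that equals one on $[0,2]$ and vanishes near $3$. Applied to $\eta U$, Theorem~\ref{thm:carleman} gives
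\[
e^{\tau\varphi_1}\norm{v_h}\lesssim e^{\tau\varphi_2+3\sqrt\lambda}\norm{v_h}+e^{\tau\max\varphi}\norm{v_h}_\omega.
\]
Choose $\tau=C_2\sqrt\lambda$, with $C_2$ so large that $\tau\ge\tau_0$ and that the first term on the right can be absorbed. This choice is allowed if $\lambda\le(c/C_2)^2h^{-2\gamma}$. Property~\ref{prop:spectral} follows, and Lemma~\ref{lem:control} gives the control.
\end{proof}

\section{Approximation of finite element functions}\label{sec:approx}
In this section, $\sigma\ge1$ and $\sigma h\le1$. We use the bilinear form and the weighted norms
\[
a_\sigma(z,v)\coloneqq(\nabla z,\nabla v)+\sigma^2(z,v),\qquad\tn{z}_w^2\coloneqq\norm{w\nabla z}^2+\sigma^2\norm{wz}^2.
\]
For $f\in L^2(\Om)$, define $Sf\in\calD$ and $S_hf\in V_h$ by
\[
a_\sigma(Sf,v)=\sigma^2(f,v)\quad\forall\,v\in H^1_0(\Om),\qquad a_\sigma(S_hf,v_h)=\sigma^2(f,v_h)\quad\forall\,v_h\in V_h.
\]
Both operators are self-adjoint on $L^2(\Om)$, and $(S-S_h)f$ is $a_\sigma$-orthogonal to $V_h$.

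\subsection{Resolvent operators}
\begin{lemma}\label{lem:stability}
There is an $\eps_0\in(0,1]$ such that, for all $w\in\calW(\eps_0\sigma)$, $f\in L^2(\Om)$ and $v_h\in V_h$,
\begin{subequations}
\begin{align}
\tn{Sf}_w+\tn{S_hf}_w&\lesssim\sigma\norm{wf},\label{eq:stab_a}\\
\norm{w(v_h-Sv_h)}+\norm{w(v_h-S_hv_h)}&\lesssim\sigma^{-1}\norm{w\nabla v_h},\label{eq:stab_b}\\
\tn{(S-S_h)f}_w&\lesssim\tn{Sf-I_hSf}_w.\label{eq:stab_c}
\end{align}
\end{subequations}
\end{lemma}
\begin{proof}
Let $V$ be $H^1_0(\Om)$ or $V_h$, and suppose that $z\in V$ satisfies $a_\sigma(z,v)=(f_0,v)+(F,\nabla v)$ for all $v\in V$. Test this equation with $w^2z$ in the first case, and with $M_wz$ in the second. By \eqref{eq:super},
\[
(1-C\eps_0)\tn{z}_w^2\lesssim\bigl(\sigma^{-1}\norm{wf_0}+\norm{wF}\bigr)\tn{z}_w.
\]
Hence $\tn{z}_w\lesssim\sigma^{-1}\norm{wf_0}+\norm{wF}$ if $\eps_0$ is small. This gives \eqref{eq:stab_a} at once. For \eqref{eq:stab_b}, take $z=v_h-Sv_h$ or $z=v_h-S_hv_h$, for which $f_0=0$ and $F=\nabla v_h$. For \eqref{eq:stab_c}, take $z=S_hf-I_hSf$, which satisfies $a_\sigma(z,v)=a_\sigma(Sf-I_hSf,v)$ for all $v\in V_h$.
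\end{proof}

Set $\eps\coloneqq\eps_0/(p+2)$, and define
\[
\beta_j\coloneqq(\sigma h)^j+(\sigma h)^{1/4}e^{-\eps\sigma\rho}\in\calW(\eps\sigma),\qquad j\ge1.
\]
These functions measure the local order of approximation, which is $j$ in the interior and $1/4$ near the boundary. They satisfy $\beta_i\beta_j\le3\beta_{i+j}$.

\begin{lemma}\label{lem:local}
Let $1\le j\le p$, and suppose that $w$ and $w\beta_j$ belong to $\calW(\eps_0\sigma)$. Then
\[
\tn{S^jf-I_hS^jf}_w\lesssim\sigma\norm{w\beta_jf}\qquad\forall\,f\in L^2(\Om).
\]
\end{lemma}
\begin{proof}
Let $z_n\coloneqq S^nf$, so that $\sigma^2z_n-\Delta z_n=\sigma^2z_{n-1}$. Cover $\Om$ by balls $B$ of radius $\sigma^{-1}$ with bounded overlap. Since $h\le\sigma^{-1}$, the concentric ball $5B$ contains $\widetilde K$ whenever $K$ meets $B$. On $6B\cap\Om$, the weights $w$ and $\beta_j$ vary by bounded factors. Let $e_B$ denote the unweighted norm $\tn{\cdot}_1$ of $z_j-I_hz_j$ over $B\cap\Om$.

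Suppose first that $6B\subset\Om$. We apply interior elliptic regularity $j$ times, on nested balls and at the scale $\sigma^{-1}$. As $j+1\le2j$, this gives $\abs{z_j}_{H^{j+1}(5B)}\lesssim\sigma^{j+1}\sum_{n=0}^j\norm{z_n}_{6B}$. By \eqref{eq:interp},
\[
e_B\lesssim(\sigma h)^j\,\sigma\sum_{n=0}^j\norm{z_n}_{6B}.
\]
Otherwise, let $\eta\in C_c^\infty(6B)$ equal one on $5B$, with derivatives of order $k$ bounded by $C\sigma^k$. Then $\eta z_j\in\calD$, and
\[
\norm{\nabla(\eta z_j)}+\sigma^{-1}\norm{\Delta(\eta z_j)}\lesssim X_B\coloneqq\norm{\nabla z_j}_{6B\cap\Om}+\sigma\norm{z_j}_{6B\cap\Om}+\sigma\norm{z_{j-1}}_{6B\cap\Om}.
\]
We have $I_hz_j=I_h(\eta z_j)$ on $B\cap\Om$, so \eqref{eq:regularity} and \eqref{eq:interp} yield $e_B\lesssim(\sigma h)^{1/4}X_B$. Here $(\sigma h)^{1/4}\lesssim\beta_j$ on $6B\cap\Om$, because $\rho\lesssim\sigma^{-1}$ on that set. Multiplying by the weights and summing the squares over the balls, we obtain
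\[
\tn{z_j-I_hz_j}_w\lesssim\tn{z_j}_{w\beta_j}+\sigma\sum_{n=0}^j\norm{w\beta_jz_n}.
\]
The bound \eqref{eq:stab_a}, with the weight $w\beta_j$, completes the proof.
\end{proof}

The discrete resolvent does not produce smooth functions. Its powers nevertheless improve the Galerkin error, as in the error analysis of parabolic problems with nonsmooth data \cite{BSTW}.

\begin{lemma}\label{lem:powers}
Let $1\le j\le p$ and $w\in\calW((\eps_0-j\eps)\sigma)$. Then
\[
\tn{(S-S_h)S_h^{j-1}f}_w\lesssim\sigma\norm{w\beta_jf}\qquad\forall\,f\in L^2(\Om).
\]
\end{lemma}
\begin{proof}
We argue by induction on $j$, using the telescoping identity
\[
SS_h^{j-1}=S^j-\sum_{i=1}^{j-1}S^{j-i}(S-S_h)S_h^{i-1}.
\]
By \eqref{eq:stab_c} and Lemma~\ref{lem:local},
\[
\tn{(S-S_h)S_h^{j-1}f}_w\lesssim\sigma\norm{w\beta_jf}+\sum_{i=1}^{j-1}\sigma\norm{w\beta_{j-i}(S-S_h)S_h^{i-1}f}.
\]
The sum is empty for $j=1$. For $i<j$, the weight $w\beta_{j-i}$ belongs to $\calW((\eps_0-i\eps)\sigma)$. The induction hypothesis therefore bounds the $i$-th term by a multiple of $\sigma\norm{w\beta_{j-i}\beta_if}\le3\sigma\norm{w\beta_jf}$.
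\end{proof}

\subsection{Approximation by regular functions}
The analogue of the approximant of \cite{Smears} is $SS_h^{-1}v_h$, that is, the solution $v\in\calD$ of $(\sigma^2-\Delta)v=(\sigma^2-\Delta_h)v_h$. We smooth it on both sides, and define
\[
J\coloneqq S^{p-1}\,(SS_h^{-1})\,S_h^{p+1}=S^pS_h^p\colon V_h\to\calD.
\]

\begin{theorem}\label{thm:approx}
Let $\sigma\ge1$ and $\sigma h\le1$. For every $w\in\calW(\eps\sigma)$ and every $v_h\in V_h$,
\begin{subequations}
\begin{align}
\norm{wJv_h}&\lesssim\norm{wv_h},\label{eq:J_a}\\
\norm{w(v_h-Jv_h)}&\lesssim\sigma^{-1}\norm{w\nabla v_h},\label{eq:J_b}\\
\norm{w(\Delta Jv_h-J\Delta_hv_h)}&\lesssim\sigma^2\bigl\lVert w\bigl((\sigma h)^{2p}+(\sigma h)^{1/4}e^{-\eps\sigma\rho}\bigr)v_h\bigr\rVert.\label{eq:J_c}
\end{align}
\end{subequations}
\end{theorem}
\begin{proof}
The first bound follows from \eqref{eq:stab_a}. The second follows from \eqref{eq:stab_a}, \eqref{eq:stab_b} and the identity
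\[
1-J=\sum_{j=0}^{p-1}S^j(1-S)+S^p\sum_{j=0}^{p-1}S_h^j(1-S_h).
\]
For the third, note that $\Delta S=\sigma^2(S-1)$, and that $S_h\Delta_h=\sigma^2(S_h-1)$ on $V_h$. Thus
\[
\Delta Jv_h-J\Delta_hv_h=\sigma^2S^{p-1}e,\qquad e\coloneqq(S-S_h)S_h^{p-1}v_h\in H^1_0(\Om).
\]
We estimate this function by duality. For $f\in L^2(\Om)$, the definition of $S$ and Galerkin orthogonality give
\[
\sigma^2(S^{p-1}e,f)=a_\sigma(e,S^pf)=a_\sigma(e,S^pf-I_hS^pf)\le\tn{e}_{w\beta_p}\,\tn{S^pf-I_hS^pf}_{1/(w\beta_p)}.
\]
The weights $w\beta_p$ and $1/(w\beta_p)$ belong to $\calW(2\eps\sigma)$, and $2\eps=\eps_0-p\eps$. By Lemmas~\ref{lem:powers} and~\ref{lem:local}, the last product is bounded by a multiple of $\sigma^2\norm{w\beta_p^2v_h}\,\norm{f/w}$. Since $\beta_p^2\le3\beta_{2p}$, this proves \eqref{eq:J_c}.
\end{proof}

\begin{remark}
The operator $J$ does not depend on $w$. We may therefore apply Theorem~\ref{thm:approx} with weights that vary with $y$, while $J$ continues to commute with $\p_y$.
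\end{remark}

\section{Discrete Carleman estimate}\label{sec:proof}
To recover $u_h$ from $Ju_h$ by means of \eqref{eq:J_b}, we need a weighted energy estimate.

\begin{lemma}\label{lem:energy}
Let $w\in\calW(\Lambda)$ on $Q$, with $\Lambda>0$ and $\Lambda h$ sufficiently small. Let $u_h\in\calX(V_h)$ and $f_h\coloneqq(\p_y^2+\Delta_h)u_h$. Then
\[
\norm{w\p_y^2u_h}_Q+\Lambda\norm{w\nabla_Qu_h}_Q+\Lambda^{1/2}\norm{w\p_yu_h}_{\Om\times\{0\}}\lesssim\norm{wf_h}_Q+\Lambda^2\norm{wu_h}_Q.
\]
\end{lemma}
\begin{proof}
For each $y$, we have $(\p_y^2u_h,z)-(\nabla u_h,\nabla z)=(f_h,z)$ for all $z\in V_h$. We first take $z=M_w\p_y^2u_h$ and integrate over $y$. Since $\nabla u_h$ vanishes at $y=0$ and $y=3$,
\[
(w^2\nabla u_h,\nabla\p_y^2u_h)_Q\le-\norm{w\nabla\p_yu_h}_Q^2+2\Lambda\norm{w\nabla u_h}_Q\norm{w\nabla\p_yu_h}_Q\le\Lambda^2\norm{w\nabla u_h}_Q^2.
\]
Together with \eqref{eq:super}, this gives $\norm{w\p_y^2u_h}_Q\lesssim\norm{wf_h}_Q+\Lambda\norm{w\nabla u_h}_Q$. Next, we take $z=M_wu_h$ and use this bound to find that
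\[
\norm{w\nabla u_h}_Q^2\lesssim\bigl(\norm{wf_h}_Q+\Lambda\norm{w\nabla u_h}_Q\bigr)\norm{wu_h}_Q.
\]
The asserted bounds for $\nabla u_h$ and $\p_y^2u_h$ follow. The other two result from integration by parts in $y$:
\begin{align*}
\norm{w\p_yu_h}_Q^2&\le\bigl(\norm{w\p_y^2u_h}_Q+2\Lambda\norm{w\p_yu_h}_Q\bigr)\norm{wu_h}_Q,\\
\norm{w\p_yu_h}_{\Om\times\{0\}}^2&\le2\bigl(\norm{w\p_y^2u_h}_Q+\Lambda\norm{w\p_yu_h}_Q\bigr)\norm{w\p_yu_h}_Q.\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem~\ref{thm:carleman}}
Let $f_h\coloneqq(\p_y^2+\Delta_h)u_h$, and introduce the weights
\[
w\coloneqq\bigl(\tau^{3/2}+\tau^2e^{-\tau\rho}\bigr)\et,\qquad w_0\coloneqq\exp\bigl(\tau\varphi(\cdot,0)-\tau\dist(\cdot,\omega_0)\bigr).
\]
Let $L-1$ be the Lipschitz constant of $\varphi$. Then $w$, $w_0$ and $\et$ belong to $\calW(L\tau)$. We take $\sigma\coloneqq K\tau$, where $K\ge L/\eps$ is fixed below. If $1\le\tau\le ch^{-\gamma}$, then
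\begin{equation}\label{eq:small}
\tau h\le c^{1/\gamma},\qquad\tau^{1/2}(\tau h)^{2p}=(\tau h^\gamma)^{2p+1/2}\le c^{2p+1/2}.
\end{equation}
Hence Theorem~\ref{thm:approx} and Lemma~\ref{lem:energy} apply once $c$ is small enough in terms of $K$.

By \eqref{eq:J_b} and Lemma~\ref{lem:energy}, there is a constant $C$, independent of $K$, such that
\[
\norm{w(u_h-Ju_h)}_Q\le CK^{-1}\bigl(\norm{wu_h}_Q+\tau^{-2}\norm{wf_h}_Q\bigr).
\]
We fix $K\ge2C$. Since $\tau^{-2}w\le2\et$, it follows that $\norm{wu_h}_Q\lesssim\norm{wJu_h}_Q+\norm{\et f_h}_Q$. Now $Ju_h\in\calX(\calD)$ and $\tau^2e^{-\tau\rho}\le\tau/\rho$, so Lemma~\ref{lem:continuous} gives
\begin{equation}\label{eq:step1}
\norm{wu_h}_Q\lesssim\norm{\et f_h}_Q+\norm{\et\Delta_QJu_h}_Q+\tau^{1/2}\norm{\et J\p_yu_h}_{\omega_0\times\{0\}}.
\end{equation}

To bound the second term on the right, we write $\Delta_QJu_h=Jf_h+(\Delta J-J\Delta_h)u_h$. We apply \eqref{eq:J_a} and \eqref{eq:J_c} for each $y$, and we use $\eps\sigma\ge\tau$. This yields
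\begin{equation}\label{eq:step2}
\norm{\et\Delta_QJu_h}_Q\lesssim\norm{\et f_h}_Q+\bigl(\tau^{1/2}(\tau h)^{2p}+(\tau h)^{1/4}\bigr)\norm{wu_h}_Q.
\end{equation}
It is here that the Hardy term is used: the boundary layer in \eqref{eq:J_c} is controlled by $w$ without the loss of a factor $\tau^{1/2}$.

For the third term, let $\delta>0$ be the distance from $\omega_0$ to $\R^d\setminus\omega$. We apply \eqref{eq:J_a} with the weight $w_0$, and then Lemma~\ref{lem:energy} with the weight $\et$, to obtain
\begin{equation}\label{eq:step3}
\begin{split}
\tau^{1/2}\norm{\et J\p_yu_h}_{\omega_0\times\{0\}}&\lesssim\tau^{1/2}\norm{\et\p_yu_h}_{\omega\times\{0\}}+\tau^{1/2}e^{-\delta\tau}\norm{\et\p_yu_h}_{\Om\times\{0\}}\\
&\lesssim\tau^{1/2}\norm{\et\p_yu_h}_{\omega\times\{0\}}+\norm{\et f_h}_Q+\tau^{1/2}e^{-\delta\tau}\norm{wu_h}_Q.
\end{split}
\end{equation}

By \eqref{eq:small}, the coefficients of $\norm{wu_h}_Q$ in \eqref{eq:step2} and \eqref{eq:step3} are as small as we wish if $c$ is small and $\tau_0$ is large. These terms can thus be absorbed into the left-hand side of \eqref{eq:step1}. Since $w\ge\tau^{3/2}\et$, this bounds the first term of \eqref{eq:carleman}. The bound for the gradient then follows from Lemma~\ref{lem:energy}.\qed

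\section{Sharpness of the bound}\label{sec:sharp}
We now show that the range of $\tau$ in Theorem~\ref{thm:carleman} is optimal up to the value of $c$. We use tensor-product elements, and $h$ denotes the largest step of the grid.

\begin{theorem}\label{thm:sharp}
Let $\Om=(0,1)^d$, $p\ge1$ and $\varphi\in C^\infty(\overline Q)$. Suppose that $\nabla_Q\varphi=(a,0,\dots,0,b)$ at some point of $Q$, with $\Real(a-ib)^{2p+1}\ne0$. For every $\theta>0$, there is a $K>0$ with the following property. For all sufficiently small $h$ and for $\tau=Kh^{-\gamma}$, there are a Cartesian mesh with steps in $[h/4,h]$ and a nonzero $u_h\in C_c^\infty((0,3);V_h)$ such that
\[
\norm{\et(\p_y^2+\Delta_h)u_h}_Q\le\theta\,\tau^{3/2}\norm{\et u_h}_Q.
\]
\end{theorem}

The hypothesis holds for $\varphi=e^{\alpha\Psi}$, with $\Psi$ given by \eqref{eq:Psi} and $\psi$ quadratic. Indeed, take $x$ close to $\p\Om$ on the line through $x_0$ parallel to the first axis, and take $y$ small, so that $a\ne0$ and $b/a$ is small. The function $u_h$ has no observation term, so it contradicts \eqref{eq:carleman} when $\theta$ is small.

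The proof adapts the quasimodes used in \cite{Hormander} to show that pseudoconvexity is necessary. Here, the numerical dispersion on the two sides of an interface overcomes the convexity of the weight. In this section, functions are complex-valued and $(\cdot,\cdot)$ is bilinear. It is enough to find a complex $u_h$, since its real or its imaginary part then has the required property.

\subsection{Discrete exponentials}
Let $\calP_p$ denote the polynomials of degree at most $p$ in one variable. On an interval, let $\pi v\in\calP_p$ agree with $v$ at the endpoints and satisfy $(\pi v-v)'\perp\calP_{p-1}$. Integration by parts shows that $\pi v-v\perp\calP_{p-2}$. The expansion of $k$ in the next lemma is the known dispersion relation of the method \cite{Ainsworth}; we also need the flux.

\begin{lemma}\label{lem:bloch}
There is a real $m_p\ne0$ with the following property. For all small $s\in\mathbb{C}\setminus\{0\}$, there are $U\in\calP_p$ and $k,F\in\mathbb{C}$ such that $U(0)=1$, $U(1)=e^k$ and
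\[
\int_0^1U'z'+s^2Uz\dd x=F\bigl(e^kz(1)-z(0)\bigr)\qquad\forall\,z\in\calP_p.
\]
Moreover, $k=s+m_ps^{2p+1}+O(s^{2p+2})$, $F=s+O(s^{2p+1})$, and $U'=s+O(s^2)$ on $[0,1]$.
\end{lemma}
\begin{proof}
Consider the equations $(U',z')+s^2(U,z)=F_1z(1)-F_0z(0)$ for all $z\in\calP_p$, on the interval $(0,1)$. Given $U(0)$ and $F_0$, they form a square system for $U$ and $F_1$. It is invertible at $s=0$, and hence for small $s$. Write $U(n)=A_n+B_n$ and $F_n=s(A_n-B_n)$ for $n=0,1$.

Let $v_\pm(x)\coloneqq e^{\pm sx}$ and $e_\pm\coloneqq\pi v_\pm-v_\pm=O(s^{p+1})$. With the fluxes $v_\pm'(0)$ and $v_\pm'(1)$, the function $\pi v_\pm$ satisfies the equations up to the residual $s^2(e_\pm,z)$. For bounded $A_0$ and $B_0$, it follows that
\begin{equation}\label{eq:U}
U=A_0\,\pi v_++B_0\,\pi v_-+O(s^{p+3}).
\end{equation}
Take $z=\pi v_\mp$ and subtract the identity $(U',v_\mp')+s^2(U,v_\mp)=[Uv_\mp']_0^1$. This gives
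\[
e^{-s}A_1-A_0=\tfrac s2(U,e_-),\qquad e^sB_1-B_0=-\tfrac s2(U,e_+).
\]
Modulo $\calP_{p-2}$, we have $\pi v_\pm=(\pm sx)^{p-1}/(p-1)!+O(s^p)$. Also, $e_\pm=(\pm s)^{p+1}e_0/(p+1)!+O(s^{p+2})$, where $e_0\coloneqq\pi(x^{p+1})-x^{p+1}$ satisfies
\[
(x^{p-1},e_0)=-\frac{(x^p,e_0')}{p}=\frac{(e_0',e_0')}{p(p+1)}>0.
\]
Hence $(U,e_\pm)=O(s^{2p})$, and $(\pi v_+,e_-)=2m_ps^{2p}+O(s^{2p+1})$ with $m_p$ real and nonzero.

The matrix that maps $(A_0,B_0)$ to $(A_1,B_1)$ is therefore $\operatorname{diag}(e^s,e^{-s})+O(s^{2p+1})$, and its first entry is $e^s(1+m_ps^{2p+1}+O(s^{2p+2}))$. Its diagonal entries differ by about $2s$. It thus has an eigenvector $(1,O(s^{2p}))$, whose eigenvalue $e^k$ differs from the first entry by $O(s^{4p+1})$. We normalize this eigenvector so that $U(0)=1$, and set $F\coloneqq F_0$. The expansions of $k$ and $F$ follow, and that of $U'$ follows from \eqref{eq:U}.
\end{proof}

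\subsection{Proof of Theorem~\ref{thm:sharp}}
Move the origin to the given point of $Q$, and write $x=(t,x')$. The parameters $K$ and $R\ge1$ are fixed for the moment. The symbols $O$ and $o$ refer to the limit $h\to0$ and may depend on them, whereas the constants in $\lesssim$ do not. Note that
\[
\tau h\to0,\qquad(\tau h)^{2p}=K^{2p+1/2}\tau^{-1/2},\qquad h^{-1}=O(\tau^{5/4}).
\]

\paragraph{The mesh}
In the variable $t$, we place a node at $0$ and use the step $h_\pm$ for $\pm t>0$, where $\{h_+,h_-\}=\{h,h/2\}$. The steps near $\p\Om$, and those in the other directions, are arbitrary in $[h/4,h]$. Let $\mu\coloneqq-\tau(a-ib)+\mu_1$, with $\mu_1$ real and of order $\tau^{1/2}$. On each side of $0$, we rescale the polynomial of Lemma~\ref{lem:bloch} for $s=\mu h_\pm$, and we continue it from one element to the next by multiplication by $e^k$. This defines a continuous piecewise polynomial $U(t)$ near $0$, with $U(0)=1$ and
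\[
U=(1+o(1))\,e^{k_\pm t},\qquad U'=(1+o(1))\,\mu U,\qquad k_\pm=\mu+m_p\mu^{2p+1}h_\pm^{2p}+o(\tau^{1/2}).
\]
The fluxes match at every node except $0$. Thus, for finite element functions $z(t)$ supported near $0$,
\begin{equation}\label{eq:glued}
(U',z')+\mu^2(U,z)=j\,z(0),\qquad j=O\bigl(\tau(\tau h)^{2p}\bigr)=O(\tau^{1/2}).
\end{equation}
Let $m\coloneqq-m_pK^{2p+1/2}\Real(a-ib)^{2p+1}\ne0$. Then
\[
\Real k_\pm=-\tau a+\mu_1+\bigl(m(h_\pm/h)^{2p}+o(1)\bigr)\tau^{1/2}.
\]
We may therefore choose the side with the finer step, and then $\mu_1$, in such a way that
\[
\Real k_\pm=-\tau a\mp(\kappa+o(1))\tau^{1/2},\qquad\kappa\coloneqq\tfrac12(1-4^{-p})\abs{m}.
\]
The number $\kappa$ is arbitrarily large if $K$ is large.

\paragraph{The quasimode}
Set $X=(T,X',Y)\coloneqq\tau^{1/2}(t,x',y)$. Let $q(X)$ be the quadratic part of the Taylor expansion of $\varphi$ at the origin, and fix $\beta$ such that $\abs{q(X)}\le(\beta-1)\abs{X}^2$. Let $\chi\in C_c^\infty(-2,2)$ equal one on $[-1,1]$, with $0\le\chi\le1$. Define
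\[
g(t,y)\coloneqq\chi(T/R)\chi(Y/R)\,e^{\beta(T+iY)^2},\qquad G_n(x_n)\coloneqq\chi(X_n/R)\,e^{-\beta X_n^2},\quad2\le n\le d,
\]
and, with $\pi$ acting elementwise in the relevant variable,
\[
u_h\coloneqq e^{i\mu y}\,\pi(gU)\prod_{n=2}^d\pi G_n.
\]
Derivatives of order $k$ of $g$ and $G_n$ are $O(\tau^{k/2})$. Uniformly for bounded $X$, we have
\[
\et\abs{e^{i\mu y}U}=e^{\tau\varphi(0)}\exp\bigl(q(X)-\kappa\abs{T}+o(1)\bigr).
\]
Let $N\coloneqq e^{\tau\varphi(0)}\tau^{-(d+1)/4}$ and $\mathcal{B}_R\coloneqq[-R,R]^{d+1}$, and define
\[
\mathcal{A}(X)\coloneqq\exp\bigl(q(X)+\beta(T^2-\abs{X'}^2-Y^2)-\kappa\abs{T}\bigr).
\]
Since $\pi(gU)=gU+o(1)\abs{U}$ and $\pi G_n=G_n+o(1)$, it follows that
\begin{equation}\label{eq:lower}
\norm{\et u_h}_Q\ge N\bigl(\norm{\mathcal{A}}_{\mathcal{B}_R}-o(1)\bigr).
\end{equation}

\paragraph{The residual}
Let $f_h\coloneqq(\p_y^2+\Delta_h)u_h$ and $w\coloneqq\et$. For each $y$, testing with $M_w\overline{f_h}$ and using \eqref{eq:super_a} shows that
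\[
\norm{wf_h}\lesssim\sup_{z\in V_h}\frac{\abs{(\p_y^2u_h,z)-(\nabla u_h,\nabla z)}}{\norm{z/w}}.
\]
For $n\ge2$, the term $-(\p_nu_h,\p_nz)$ is obtained from $(u_h,z)$ by replacing $\pi G_n$ with $G_n''=O(\tau)$. These terms contribute $O(\tau)N$ to $\norm{wf_h}_Q$.

For the remaining terms, fix $x'$ and $y$, omit the factor $e^{i\mu y}\prod_n\pi G_n$, and let $(\cdot,\cdot)$ and primes refer to $t$. By the definition of $\pi$ and by \eqref{eq:glued},
\[
-((\pi(gU))',z')=-((gU)',z')=-(U',(gz)')+(2g'U'+g''U,z),
\]
\[
-(U',(gz)')=-(U',(\pi(gz))')=\mu^2(U,\pi(gz))-j\,g(0,y)z(0).
\]
The expression to be estimated is thus
\[
\bigl(\pi\bigl[(-\mu^2g+2i\mu\p_yg+\p_y^2g)U\bigr],z\bigr)+\mu^2(U,\pi(gz))+(2g'U'+g''U,z)-j\,g(0,y)z(0).
\]
On each element, $\norm{\pi(\zeta v)-\zeta v}\lesssim h\norm{\zeta'}_{L^\infty}\norm{v}$ for $v\in\calP_p$ and smooth $\zeta$. Removing both occurrences of $\pi$ therefore changes the bound for $\norm{wf_h}_Q$ by $O(\tau^{5/2}h)N=o(\tau^{3/2})N$, and the terms in $\mu^2$ then cancel. The second derivatives of $g$ contribute $O(\tau)N$, and replacing $U'$ by $\mu U$ costs $o(\tau^{3/2})N$. By the inverse inequality for $z(0)$, the term in $j$ contributes
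\[
O\bigl(\tau^{1/2}h^{-1/2}\tau^{1/4}\bigr)N=O(\tau^{11/8})N.
\]
There remains $2\mu((\p_t+i\p_y)g\,U,z)$. The operator $\p_t+i\p_y$ annihilates $e^{\beta(T+iY)^2}$, so it acts only on the cutoff functions, whose first derivatives are bounded by a multiple of $\tau^{1/2}/R$. We conclude that
\begin{equation}\label{eq:upper}
\norm{\et f_h}_Q\lesssim\tau^{3/2}N\bigl(R^{-1}\norm{\mathcal{A}}_{\mathcal{B}_{2R}}+o(1)\bigr).
\end{equation}

\paragraph{Choice of the parameters}
Given $R$, take $K$ so large that $\kappa\ge8\beta R$. On $\mathcal{B}_{2R}$, we have $2\beta T^2\le\kappa\abs{T}/2$, and hence
\[
\mathcal{A}\le\exp\bigl(-\kappa\abs{T}/2-\abs{X'}^2-Y^2\bigr),\qquad\norm{\mathcal{A}}_{\mathcal{B}_{2R}}^2\lesssim\kappa^{-1}.
\]
On the other hand, $\mathcal{A}\gtrsim1$ on the part of $\mathcal{B}_1$ where $\abs{T}\le\kappa^{-1}$, so $\norm{\mathcal{A}}_{\mathcal{B}_R}^2\gtrsim\kappa^{-1}$. By \eqref{eq:lower} and \eqref{eq:upper},
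\[
\limsup_{h\to0}\frac{\norm{\et f_h}_Q}{\tau^{3/2}\norm{\et u_h}_Q}\lesssim\frac1R.
\]
Taking $R$ large in terms of $\theta$ completes the proof.\qed

\section{Conclusion}\label{sec:conclusion}
An approximation of finite element functions by regular functions transfers Carleman estimates to arbitrary shape-regular meshes of Lipschitz polytopes. For elements of degree $p$, the large parameter may be taken up to order $h^{-4p/(4p+1)}$, and in general no further. This gives a discrete Lebeau--Robbiano inequality, and controls of uniformly bounded cost for the semidiscrete heat equation with an exponentially small final state, with no structure required of the mesh and no geometric condition on the control region.

\end{document}
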